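\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\JJ}{{\mathbb J}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\renewcommand{\SS}{{\mathcal S}}
\renewcommand{\AA}{{\mathcal A}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subset}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\la}{\lambda}
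\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\Fr}{Fr}

\title[Langlands parameters for curves over local fields]{Langlands parameters for Hecke eigenvalues on curves over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Langlands parameters to the Hecke eigenvalues on half-densities on the stack of $G$-bundles, for a curve with good reduction over a non-archimedean local field. Here $G$ is any split semisimple group whose Coxeter numbers are smaller than the residue characteristic. Outside finitely many residue discs, every system of eigenvalues is a local transfer of the Frobenius classes of a Galois parameter of the special fiber. This parameter belongs to a smaller reductive group or to a metaplectic double cover of one. The proof develops Moy--Prasad theory for automorphic functions on the nilpotent extensions of the special fiber, for all lengths at once.
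\end{abstract}

\maketitle

\section{Introduction}

\subsection{The spectral problem for curves over local fields}

For a curve over a finite field, the Hecke eigenvalues of a cuspidal function on the stack $\Bun_G$ of $G$-bundles are the Frobenius classes of an $l$-adic local system for the dual group. This is due to Drinfeld for $\GL_2$, to L.~Lafforgue for $\GL_n$, and to V.~Lafforgue \cite{Laf} in general. For a curve over a local field $K$ there are still commuting Hecke operators, which now act on half-densities (see \cite{BK1}, \cite{Ko}, \cite{EFK1}). For archimedean $K$ their spectrum is expected to be described by opers. For non-archimedean $K$, Braverman and Kazhdan \cite[Sec.\ 1.2]{BK2} pose the problem of relating the spectrum to Galois data, without proposing an answer.

In the case of good reduction, Braverman, Kazhdan and Polishchuk \cite{BKP} approach this problem through automorphic functions on the reductions $C_n$ of the curve modulo powers of the maximal ideal (see also \cite{BKPW}). The case $n=1$ is classical. For $n=2$ they decompose automorphic functions according to coadjoint orbits and, building on \cite{KY}, analyze all the orbits for $\PGL_2$. Wong \cite{Wo} treats further orbits and the group $\PGL_3$, still for $n=2$. In higher rank the orbits that are not semisimple are a serious obstacle. Other results on the eigenvalues concern ${\mathbb P}^1$ with level structures (see \cite{EFK2}, \cite{BK3}).

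We attach Galois parameters to Hecke eigenvalues for every semisimple group, with no bound on $n$. The main point is that a bundle over $K$ has many integral models. Inside the space of half-densities one may therefore move in a Bruhat--Tits building attached to the special fiber, and such moves remove the nilpotent parts of the orbits.

\subsection{Adeles, half-densities and eigenfunctions}

Let $K$ be a non-archimedean local field, of any characteristic, with ring of integers $O$, uniformizer $\pi$, and residue field of order $q$ and characteristic $p$. Let $C$ be a smooth proper curve over $O$ with geometrically connected fibers. Put $C_n=C\ot O/\pi^n$ and $\ov{C}=C_1$.

Let $G$ be a split semisimple group over $\Z$ with a split maximal torus $T$. {\it Throughout, $p$ is larger than the Coxeter number of each simple factor of $G$.} Then $p$ is odd and prime to the order of the Weyl group, and the Killing form $\lan\cdot,\cdot\ran$ on $\fg(O)$ is perfect.

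We write $F$, $\A$, $\OO$ for the inverse limits over $n$ of the generic stalk, the adeles and the integral adeles of $C_n$ (see \cite[Sec.\ 1.2]{BKP}). The components of $\A$ and $\OO$ at a closed point $v\in\ov{C}$ are $F_v$ and $\OO_v$, and $q_v$ is the order of the residue field at $v$. A bar denotes reduction modulo $\pi$. Thus $F$ and $F_v$ are complete discrete valuation rings with uniformizer $\pi$, whose residue fields are the global field $\ov{F}$ and its completion $\ov{F}_v$. Put $F_K=F[1/\pi]$. We fix a nontrivial character $\psi$ of $\ov{\A}/\ov{F}$ and also view it as a character of $\A$.

Let $\SS$ be the space of Schwartz half-densities on $\Bun_G(K)$, in the sense of \cite{GK} and \cite{BK2}, supported on the bundles that extend to $C$. These bundles include all the generically trivial ones. For a closed point $c\in C_K$, always assumed separable over $K$, and a dominant coweight $\la$, there is a Hecke operator $H_{c,\la}$ on $\SS$ (see Sec.\ \ref{hecke-sec}).

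\begin{definition}
A {\it generalized eigenfunction} with eigenvalues $\beta(c,\la)$ is a nonzero linear functional $D$ on $\SS$ such that $D\circ H_{c,\la}=\beta(c,\la)D$ for all $c$ and $\la$.
\end{definition}

No growth or regularity condition is imposed on $D$. Under the conjectures of \cite{BK2} comparing $\SS$ with $L^2$, square-integrable eigenfunctions give examples.

\subsection{Towers: definitions}

Let $\Delta\sub X_*(T)\ot\R$ be the closed fundamental alcove. A point $x\in\Delta$ defines a parahoric group scheme $\GG_x$ over $O$ with reductive quotient $\ov{G}_x$, and $\GG_0=G$. It also defines the Moy--Prasad lattices $\fg_{x,a}\sub\fg(F_K)$, $a\in\R$. The lattice $\fg_{x,a}$ is spanned over $F$ by the $\pi^j\fg_\alpha$ with $j+\alpha(x)\ge a$, where $\alpha$ is a root or $0$. As usual, $a+$ stands for $a+\epsilon$ with small $\epsilon>0$. We put $\ov{\fg}_{x,a}=\fg_{x,a}/\fg_{x,a+}$, give subspaces the induced filtration, and often omit $x$.

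\begin{definition}\label{tower-def}
(i) A nonzero semisimple element $\xi\in\fg(F_K)$ is {\it good of slope $r>0$} if all nonzero eigenvalues of $\ad\xi$ have valuation $-r$.

(ii) For such $\xi$, let $E=F_K[\ad\xi]$, and let $E_a$ be the set of elements of valuation $\ge a$ in this \'etale algebra. A continuous unitary character $\theta$ of $(E_0\ot_F\A)^*/E_0^*$ is {\it adapted} to $\xi$ if
$$\theta(1+z)=\psi(\operatorname{Tr}_{E/F_K}(z\cdot\ad\xi)) \ \text{ for } z\in E_r\ot_F\A.$$

(iii) A {\it tower} $\bt$ consists of a point $x\in\Delta$, commuting good elements $\xi_i\in\fg_{x,-r_i}$ of slopes $r_1>\dots>r_d>0$, where $d\ge0$, and characters $\theta_i$ adapted to the $\xi_i$.
\end{definition}

Adapted characters always exist, since the condition prescribes $\theta$ on a compact subgroup. They are Hecke characters for thickenings of spectral curves.

Given a tower, let $\fg^i$ be the centralizer of $\xi_1,\dots,\xi_i$ in $\fg^0=\fg(F_K)$, and put
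$$\fn^i=[\xi_i,\fg^{i-1}],\qquad \fm=\fg^d,\qquad s_i=r_i/2.$$
Let $\ov{M}$ be the identity component of the stabilizer in $\ov{G}_x$ of the classes $\ov{\xi}_i\in\ov{\fg}_{-r_i}$. It is a reductive group over $\ov{F}$. It acts on the symplectic space
$$V=\bigoplus_i V^i,\qquad V^i=\ov{\fn}^i_{s_i}\ \text{ with the form }\lan\ov{\xi}_i,[Y,Z]\ran.$$
Let $\wt{M}$ be the double cover of $\ov{M}(\ov{\A})$ pulled back from the metaplectic group of $V$. For almost all $v$ we have the spherical Hecke algebra $\HH(\wt{M}_v)$, which acts on spherical vectors of genuine representations.

The cover need not split. For example, take $G=\operatorname{Sp}_6$, $x=(\frac12,\frac14,0)$, $d=1$, and $\xi_1^2=\pi^{-1}$ in the standard representation. Then $\ov{M}=\operatorname{SL}_2$ and $\dim V=2$.

\subsection{Langlands parameters: the main results}

An element $g\in\GG_x(\A)$ defines a $\GG_x$-bundle on $C_n$. Averaging over the liftings of this bundle to $C$ gives an element $\delta_{x,n}(g)\in\SS$. To a tower $\bt$ we attach a pro-unipotent subgroup $J\sub\GG_x$ and a character $\chi$ of $J(\A)$, trivial on $J(F)$ (see Sec.\ \ref{groups-sec}). For large $n$ put
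$$W_\bt(g)=\int_{J(F)\backslash J(\A)}\chi(u)^{-1}\,\delta_{x,n}(ug)\,du.$$

\medskip\noindent
{\bf Theorem A}. {\it The elements $W_\bt(g)$, for all towers $\bt$ and all $g\in\GG_x(\A)$, span $\SS$.}
\medskip

Let $\HH_{x,v}$ be the convolution algebra of compactly supported $\GG_x(\OO_v)$-invariant measures on $\GG_x(F_v)/\GG_x(\OO_v)$. This set is the inverse limit of its reductions modulo $\pi^n$, which are discrete. For $x=0$ the algebra maps to the noncommutative local Hecke algebras of the $C_n$ studied in \cite{BKP}. If $c$ specializes to $v$, then $H_{c,\la}$ is given by an element $h_{c,\la}\in\HH_{x,v}$ (Lemma \ref{hecke-lem}).

\medskip\noindent
{\bf Proposition B}. {\it For every tower $\bt$ and almost all $v$, the local integral \eqref{sat-eq} defines an algebra homomorphism $\Sat_{\bt,v}:\HH_{x,v}\to\HH(\wt{M}_v)$.}
\medskip

Fix a prime $l\ne p$ and an isomorphism $\C\simeq\ov{\mathbb Q}_l$. For a Levi subgroup $L$ of an $\ov{F}$-parabolic of $\ov{M}$, let $\wt{L}$ be the induced cover and ${}^L\wt{L}$ its $L$-group (see \cite{Z}). By the constant term homomorphism and the Satake isomorphism, an element of $\HH(\wt{M}_v)$ is a function on the Frobenius classes at $v$ in ${}^L\wt{L}$. Our main result is the following.

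\medskip\noindent
{\bf Theorem C}. {\it Let $D$ be a generalized eigenfunction with eigenvalues $\beta(c,\la)$. Then there exist a tower $\bt$, a Levi subgroup $L\sub\ov{M}$, a Langlands parameter
$$\sigma:\operatorname{Weil}(\ov{F})\to{}^L\wt{L}(\ov{\mathbb Q}_l)$$
attached to a genuine cuspidal automorphic representation of $\wt{L}$, and a finite set $\Sigma\sub\ov{C}$, such that
$$\beta(c,\la)=\Sat_{\bt,v}(h_{c,\la})\bigl(\sigma(\Fr_v)\bigr)$$
for every $v\notin\Sigma$, every $c$ specializing to $v$, and every $\la$.}
\medskip

The points $c$ may be arbitrarily ramified over $K$. As in \cite{Laf}, this is the direction from the automorphic side to the Galois side. We do not determine which pairs $(\bt,\sigma)$ occur for $\SS$, or their multiplicities. On nilpotent extensions, however, all of them occur once a level structure is allowed.

\medskip\noindent
{\bf Proposition D}. {\it Let $\bt$ be a tower, and let $n\ge1$ exceed its slopes. Let $f\ne0$ be a genuine automorphic function on $\wt{M}$ which is a Hecke eigenfunction at almost all places. Then there is a nonzero function on $\GG_x(F/\pi^n)\backslash\GG_x(\A/\pi^n)$, invariant under an open compact subgroup, on which every $h\in\HH_{x,v}$, for almost all $v$, acts by the eigenvalue of $\Sat_{\bt,v}(h)$ on $f$.}

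\subsection{The case $x=0$: explicit eigenvalues}

Assume that $x=0$, and that the closure of $c$ is a simple divisor in the sense of \cite{BKP}, i.e., is \'etale over $O$. Let $f_c\in\OO_v$ be its equation. Fix $n\ge1$ exceeding the slopes. For almost all $v$, the centralizer $M$ of the $\xi_i$ is a reductive group over $\OO_v/\pi^n$, and the $\theta_i$ define a character $\phi_v$ of $M(F_v/\pi^n)$.

Let $X_v^+$ be the set of dominant cocharacters of $M$ defined over $\OO_v/\pi^n$. For $\mu\in X_v^+$, let $T_\mu\in\HH(\wt{M}_v)$ be the normalized operator of the corresponding double coset (see Sec.\ \ref{E-sec}, where the scale of $h_{c,\la}$ is also fixed). Put
$$d_i(\mu)=\sum_{\alpha\text{ in }\fn^i}\max(\lan\alpha,\mu\ran,0),\qquad \kappa(\mu)=\sum_i s_i\,d_i(\mu).$$

\medskip\noindent
{\bf Theorem E}. {\it In this situation, for almost all $v$,
$$\Sat_{\bt,v}(h_{c,\la})=q_v^{-\lan\rho,\la\ran}\sum_{\mu}q_v^{-\kappa(\mu)}\,\phi_v(\mu(f_c))\,T_\mu+(\text{lower terms}).$$
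The sum is over the $\mu\in X_v^+$ that are conjugate in $G$ to $\la$. The lower terms are supported on double cosets of cocharacters conjugate to dominant coweights $\la'<\la$. In particular, they are absent if $\la$ is minuscule.}
\medskip

For example, if all $r_i$ are odd, then $V=0$ and $\sigma$ takes values in the usual $L$-group of $\ov{M}$. For minuscule $\la$, Theorem C then reads
$$\beta(c,\la)=q_v^{-\lan\rho,\la\ran}\sum_\mu q_v^{-\kappa(\mu)}\,\phi_v(\mu(f_c))\,\tr\varrho_\mu(\sigma(\Fr_v)),$$
where $\varrho_\mu$ is the representation of the local $L$-group with highest weight $\mu$.

The methods come from the representation theory of $p$-adic groups. Lowering the depth by moving in the building is the idea of Moy and Prasad \cite{MP}, and Yang \cite{Ya} carried it over to categorical representations. Our groups, and the use of Weil representations, are adelic versions of Yu's construction \cite{Yu}. Theorem A is a global analog of the exhaustion theorems of Kim \cite{Kim} and Fintzen \cite{F}, and its proof follows the pattern of \cite{F}. Since our residue field $\ov{F}$ is neither finite nor perfect, we prove the required structure theory directly.

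In Section \ref{half-sec} we define Fourier coefficients in $\SS$ and show that they do not depend on the parahoric used to compute them. Section \ref{good-sec} treats good elements and the groups attached to a tower. In Section \ref{descent-sec} we prove Theorem A. The remaining results are proved in Section \ref{transfer-sec}.

\section{Half-densities and parahoric bundles}\label{half-sec}

This section contains all the facts about $\SS$ that we use. The later arguments are group-theoretic.

\subsection{Integral models}

Put $\LL=|\omega_{\Bun_G}|^{1/2}$. We use the following description of the Schwartz space (see \cite{GK}, \cite[Sec.\ 2]{BK2}). Let $S\to\Bun_G$ be a smooth morphism from a $K$-variety, and let $\varphi$ be a compactly supported smooth measure on $S(K)$ with values in $\LL^{-1}$. These data define a class $[S,\varphi]$. Such classes span the Schwartz space, and they do not change when $\varphi$ is pushed forward along a smooth morphism over $\Bun_G$.

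Let $\Bun_x$ be the stack over $O$ of $\GG_x$-bundles on $C$. It is smooth, with generic fiber $\Bun_G$. Its open substacks of finite type have the form $[Y/\GL_N]$, as one sees by embedding $\GG_x$ in a general linear group with quasi-affine quotient. The integral structure on the canonical bundle trivializes $\LL$ on $\Bun_x(O)$.

For a $\pi$-adically complete flat $O$-algebra $R$ and $a>0$, let $G_{x,a}(R)\sub\GG_x(R)$ be the Moy--Prasad subgroup. Thus $G_{x,n}$ is the $n$th congruence subgroup, and $G_{x,0+}(R)$ is the kernel of the surjection $\GG_x(R)\to\ov{G}_x(\ov{R})$. For a subgroup $J$ we write $[J]=J(F)\backslash J(\A)$.

An element $g\in\GG_x(\A)$ defines compatible bundles on the $C_n$, hence a bundle $P_g\in\Bun_x(O)$. Choose a smooth chart $S\to\Bun_x$ and a point $s\in S(O)$ over $P_g$. Let $\varphi_{s,n}$ be the uniform probability measure on the ball of points congruent to $s$ modulo $\pi^n$. We put $\delta_{x,n}(g)=[S,\varphi_{s,n}]$. By the next lemma this does not depend on $(S,s)$.

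\begin{lemma}\label{measure-lem}
(i) Let $S\to\Bun_x$ be a morphism from an $O$-scheme of finite type which is smooth on the generic fiber. Let $\varphi$ be a smooth measure on $S(O)$. Then $[S,\varphi]$ depends only on the image of $\varphi$ on the set of isomorphism classes of $\Bun_x(O)$.

(ii) The image of $\varphi_{s,n}$ equals the image of the invariant probability measure on $[G_{x,n}]$ under $u\mapsto P_{ug}$.
\end{lemma}

\begin{proof}
(i) Let $S$ map to $[Y/\GL_N]$, and let $S'\to S$ be the corresponding $\GL_N$-torsor. Lift $\varphi$ to a $\GL_N(O)$-invariant measure on $S'(O)$, and push it forward to $Y(O)$. The result is a smooth invariant measure with the same class. It is determined by its image on $Y(O)/\GL_N(O)$, which is the set of isomorphism classes.

(ii) It suffices to compare the two measures modulo $\pi^m$ for all $m\ge n$. They agree for $m=n$. The liftings of a bundle $P$ from $C_m$ to $C_{m+1}$ form a torsor under $H^1(\ov{C},\ad\ov{P})$. The tangent space of $S$ surjects onto this group, and so does $[G_{x,m}/G_{x,m+1}]$. Hence both measures pass from $m$ to $m+1$ by choosing a lifting uniformly.
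\end{proof}

The elements $\delta_{0,n}(g)$ span $\SS$ (cf.\ \cite{BKPW}). Indeed, in a large enough presentation $[Y/\GL_N]$ over $O$, an element of $\SS$ is given by a measure on $\GL_N(K)Y(O)$. This measure can be cut into translates of balls in $Y(O)$, and every $G$-bundle on $C$ has the form $P_g$ by \cite[Sec.\ 1.2]{BKP}.

\subsection{Fourier coefficients}

By a {\it pair} $(J,\chi)$ at $x$ we mean the following data. First, there is a closed subgroup $J(\A)\sub G_{x,0+}(\A)$ containing $G_{x,n}(\A)$ for large $n$. We require that the graded pieces of $J(F)=J(\A)\cap\GG_x(F)$ be $\ov{F}$-subspaces of the $\ov{\fg}_a$, and that those of $J(\A)$ be their tensor products with $\ov{\A}$. Then $[J]$ is compact and has an invariant probability measure. Second, there is a continuous character $\chi$ of $J(\A)$, trivial on $J(F)$ and on $G_{x,n}(\A)$ for large $n$. Put
$$W_x(J,\chi;g)=\int_{[J]}\chi(u)^{-1}\delta_{x,n}(ug)\,du,\qquad g\in\GG_x(\A).$$
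This is a finite sum. By Lemma \ref{measure-lem} it is the class determined by the image of $\chi^{-1}du$ under $u\mapsto P_{ug}$, so it does not depend on $n$. Let $\SS(J,\chi)$ be the span of these elements over all $g$.

\begin{lemma}\label{indep-lem}
The space $\SS(J,\chi)$ is contained in $\SS$. It does not depend on the point $x\in\Delta$ such that $J\sub G_{x,0+}$.
\end{lemma}

\begin{proof}
Let $o$ be an interior point of $\Delta$. Then $\GG_o(R)$ is the preimage in $\GG_x(R)$ of a Borel subgroup of $\ov{G}_x$, and $G_{x,0+}\sub G_{o,0+}$. The Iwasawa decomposition gives $\GG_x(\A)=\GG_o(\A)\GG_x(\OO)$. So we may take $g\in\GG_o(\A)\sub G(\A)$, which proves the first assertion.

The morphism $\Bun_o\to\Bun_x$ is the identity on generic fibers. The two trivializations of $\LL$ at $P\in\Bun_o(O)$ differ by $q^{\pm e/2}$. Here $e$ is the Euler characteristic of the vector bundle on $\ov{C}$ associated with $P$ and the representation $\operatorname{Lie}\GG_x/\operatorname{Lie}\GG_o$. The determinant of this representation is trivial on $G_{o,0+}$, so $e$ is the same for all $P_{ug}$ with $u\in J(\A)$. By Lemma \ref{measure-lem}, $W_o(J,\chi;g)$ is a positive multiple of $W_x(J,\chi;g)$.
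\end{proof}

\begin{lemma}\label{fourier-lem}
Let $(J,\chi)$ and $(J',\chi')$ be pairs at $x$ with $J\sub J'$ and $\chi'|_J=\chi$.

(i) Conjugating a pair by an element of $\GG_x(F)$ does not change $\SS(J,\chi)$.

(ii) Suppose that $J$ is normal in $J'$, and that $J'/J$ is the vector group of an $\ov{F}$-space $U$. Then $\SS(J,\chi)=\sum_{\zeta\in U^\vee}\SS(J',\chi'\cdot(\psi\circ\zeta))$. In particular, if these pairs are all conjugate under $\GG_x(F)$, then $\SS(J,\chi)=\SS(J',\chi')$.

(iii) In general $\SS(J',\chi')\sub\SS(J,\chi)$.
\end{lemma}

\begin{proof}
Part (i) follows from the left $\GG_x(F)$-invariance of $\delta_{x,n}$. Part (ii) is the Fourier expansion of the locally constant function $u\mapsto\chi'(u)^{-1}W_x(J,\chi;ug)$ on $(U\ot\ov{\A})/U$. For (iii), apply (ii) along the chain of subgroups $J\cdot(J'\cap G_{x,a})$.
\end{proof}

\subsection{Hecke operators: modular and adelic definitions}\label{hecke-sec}

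Let $c$ specialize to $v$, and let $f_c\in\OO_v$ be an equation of its closure. Let $\Gr_c$ be the set of $K(c)$-points of the affine Grassmannian at $c$, and let $\Gr_{c,\la}$ be the Schubert cell.

We recall the definition of $H_{c,\la}$ (see \cite{BK1}, \cite[Sec.\ 5]{BK2}, \cite{BKPW}). If $P$ is trivialized on the formal neighborhood of $c$, then $y\in\Gr_c$ defines a modification $P^y$. The line $\LL_P\ot\LL_{P^y}^{-1}$ depends only on $y$, through the relative determinant of the adjoint lattices. By a theorem of Beilinson and Drinfeld, $\Gr_{c,\la}$ carries a measure with values in these lines which is invariant under the arc group. It is unique up to a constant, which we fix. By \cite{BK1} it is locally finite on the closure of the cell. Now take $S$ smooth over the stack of bundles with a sufficiently deep level structure at $c$, and let $S^y$ be the modified family. Then $H_{c,\la}[S,\varphi]$ is the integral of $[S^y,\varphi]$ against this measure.

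\begin{lemma}\label{hecke-lem}
For each $x\in\Delta$ there is an element $h_{c,\la}\in\HH_{x,v}$, defined in terms of $\OO_v$, $c$ and $\la$ alone, such that
$$H_{c,\la}\,\delta_{x,n}(g)=\int\delta_{x,n}(gy)\,dh_{c,\la}(y).$$
The same formula therefore holds for $W_x(J,\chi;g)$.
\end{lemma}

\begin{proof}
A $G$-bundle on the punctured spectrum of $\OO_v$ extends to $\OO_v$ by \cite[Thm.\ 6.13]{CS}, and is then trivial by Lang's theorem. Hence $\Gr_c=G(\OO_v[1/f_c])/G(\OO_v)$. By the Iwasawa decomposition over $\ov{F}_v$, this quotient does not change if $G$ is replaced by $\GG_o$, and then by $\GG_x$. We obtain an inclusion
$$\Gr_c\sub\GG_x(F_v)/\GG_x(\OO_v).$$
The right-hand side is also independent of $x$, as a topological space.

This inclusion is continuous on Schubert varieties. Indeed, take $x=0$ and embed $G$ in $\GL_N$. A Schubert variety maps to the Grassmannian of the finite free $O$-module $(f_c^{-m}\OO_v/f_c^m\OO_v)^N$ for some $m$, and reduction modulo $\pi^n$ is locally constant there.

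The relative determinant of $\operatorname{Lie}\GG_x\ot\OO_v$ and its translate by $y$ is an $O$-line. It gives a continuous $\GG_x(\OO_v)$-invariant trivialization of $\LL_P\ot\LL_{P^y}^{-1}$, which agrees with the trivialization of $\LL$ on $\Bun_x(O)$. It turns the measure on $\Gr_{c,\la}$ into an element $h_{c,\la}\in\HH_{x,v}$.

Finally, compute $\delta_{x,n}(g)$ with an affine chart $S$ of the stack of $\GG_x$-bundles with a deep level structure along the closure of $c$. The modified family $S^y$ is again a smooth chart of $\Bun_x$, and it sends $s$ to $P_{gy}$. So $[S^y,\varphi_{s,n}]=\delta_{x,n}(gy)$.
\end{proof}

\section{Good elements and the groups attached to a tower}\label{good-sec}

In this section $x\in\Delta$ is fixed. In Sec.\ \ref{log-sec} and \ref{jordan-sec} we prepare the linear algebra, and in Sec.\ \ref{groups-sec} we construct the pair $(J,\chi)$.

\subsection{A substitute for the logarithm}\label{log-sec}

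Let $\log g\in\fg$ be the orthogonal projection of $\Ad(g)-1$ to $\ad\fg\sub\operatorname{End}\fg$ with respect to the trace form. This is a quasi-logarithm in the sense of \cite{KV}. It commutes with conjugation and does not depend on $x$.

\begin{lemma}\label{log-lem}
Let $R$ be a $\pi$-adically complete flat $O$-algebra. Let $g\in G_a(R)$ and $h\in G_b(R)$, where $a,b>0$.

(i) The operator $\Ad(g)-1-\ad(\log g)$ raises the filtration by $2a$, and
$$\log(gh)\equiv\log g+\log h+\tfrac12[\log g,\log h]\mod\fg_{(a+b)+}(R).$$

(ii) The map $\log:G_a(R)\to\fg_a(R)$ is bijective. We denote its inverse by $\exp$.

(iii) The element $g$ fixes $\xi\in\fg(R[1/\pi])$ if and only if $[\log g,\xi]=0$.
\end{lemma}

\begin{proof}
The projection is $T$-equivariant and defined over $O$, so it preserves the filtrations. On the torus and on the root subgroups, $\Ad(g)-1$ lies in $\ad\fg_a(R)$ up to operators raising the filtration by $2a$. This property passes to products. It gives the first claim, and shows that $\log$ induces the standard isomorphism $G_a/G_{a+}\simeq\fg_a/\fg_{a+}$.

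Next, $\log(gh)-\log g-\log h$ is the projection of $(\Ad g-1)(\Ad h-1)$. The projection of $\ad Y\ad Z$ is $\frac12[Y,Z]$, because the anticommutator is self-adjoint for the Killing form, while $\ad\fg$ consists of skew-adjoint operators. This proves (i), and (ii) follows by successive approximation. For (iii), apply (ii) over $R[\epsilon]/(\epsilon^2)$ to $g$ and its conjugate by $1+\epsilon\pi^N\xi$, with $N$ large.
\end{proof}

\subsection{Jordan decomposition and stabilizers}\label{jordan-sec}

Using multiplication by $\pi$ to identify $\ov{\fg}_a$ with $\ov{\fg}_{a+1}$, put $\ov{\fg}=\bigoplus_{a\in\R/\Z}\ov{\fg}_a$. This is the Lie algebra $\fg(\ov{F})$, graded so that $\fg_\alpha$ has degree $\alpha(x)$. The group $\ov{G}_x$ is identified with the subgroup of $G$ generated by $T$ and the root subgroups of degree $0$. Let $\Omega$ be an algebraically closed valued extension of $F_K$ with value group $\R$ and valuation ring $O_\Omega$. For $p$-adic groups, statements like the next one go back to \cite{AR}.

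\begin{lemma}\label{jordan-lem}
Let $\eta\in\fg_{-r}$ with $r>0$.

(i) One can write $\eta=\xi+\nu$ with $\xi,\nu\in\fg_{-r}$, so that $\xi$ is zero or good of slope $r$, the element $\xi$ commutes with the centralizer of $\eta$, and $\ov{\nu}$ is nilpotent.

(ii) If $\eta$ is good of slope $r$, then $\ad\eta$ is diagonal in a basis of $\fg(\Omega)$ that splits the filtration.
\end{lemma}

\begin{proof}
Over $\Omega$ we can conjugate by an element of $T$ and rescale $\eta$, so as to have $x=0$ and $r=0$. Since $G(O_\Omega)$ acts transitively on Borel subalgebras, we may assume that $\eta=t+u$, where $t\in\ft(O_\Omega)$ and $u$ is a sum of positive root vectors. Let $\Phi'$ be the set of roots $\alpha$ such that $\alpha(t)$ is not a unit. By induction on the height, conjugation by integral unipotent elements removes the components of $u$ outside $\Phi'$. Then $\eta$ lies in $\fg'=\ft\oplus\bigoplus_{\alpha\in\Phi'}\fg_\alpha$.

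Let $\xi$ be the average of $t$ over the Weyl group of $\Phi'$. This group fixes the reduction of $t$, so $\ov{\xi}=\ov{t}$. Hence $\alpha(\xi)$ is zero for $\alpha\in\Phi'$ and is a unit otherwise, and $\eta-\xi$ has nilpotent reduction.

It remains to see that $\xi$ is defined over $F_K$. In the original scale, $\fg'$ is the sum of the generalized eigenspaces of $\ad\eta$ with eigenvalues of valuation $>-r$. It is defined over $F_K$ because $F_K$ is complete. It is the direct sum of its center and its derived algebra, and $\xi$ is the central component of $\eta$. Since $\fg'$ contains the centralizer of $\eta$, we get (i). If $\eta$ is good, then $\ad\eta$ vanishes on $\fg'$, so $\eta=\xi$. This gives (ii).
\end{proof}

Now fix a tower. By Lemma \ref{jordan-lem}(ii), the $\ov{\xi}_i$ are semisimple, and $E_a\fg_b\sub\fg_{a+b}$ for $E=F_K[\ad\xi_i]$. Hence the orthogonal decomposition
\begin{equation}\label{dec-eq}
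\fg(F_K)=\fm\oplus\fn^d\oplus\dots\oplus\fn^1
\end{equation}
is compatible with the filtration, and $\ad\ov{\xi}_i$ is invertible on $\ov{\fn}^i$. On each summand the Killing form pairs the graded pieces of degrees $a$ and $-a$ perfectly.

Let $\ov{G}^i$ be the identity component of the stabilizer of $\ov{\xi}_1,\dots,\ov{\xi}_i$ in $\ov{G}_x$, so that $\ov{G}^d=\ov{M}$. From now on $R$ is one of $F$, $F_v$, $\A$. Let $G^i_0(R)$ be the group of elements of $\GG_x(R)$ that fix $\xi_1,\dots,\xi_i$ and reduce into $\ov{G}^i$. For $a>0$ put $G^i_a=G^i_0\cap G_a$, which equals $\exp\fg^i_a$ by Lemma \ref{log-lem}. We write $M_a=G^d_a$.

\begin{lemma}\label{stab-lem}
(i) The group $\ov{G}^i$ is reductive with Lie algebra $\ov{\fg}^i_0$. The orbit map $\ov{G}^{i-1}/\ov{G}^i\to\ov{\fg}_{-r_i}$ of $\ov{\xi}_i$ is finite.

(ii) Every nonzero nilpotent $\ov{\nu}\in\ov{\fm}_a$ is a vector of positive weight for some cocharacter of $\ov{M}$ defined over $\ov{F}$.

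(iii) The map $G^i_0(R)\to\ov{G}^i(\ov{R})$ is surjective.
\end{lemma}

\begin{proof}
Over $\ov{F}$, the map $\log:G\to\ov{\fg}$ is \'etale at $1$ and sends $\ov{G}_x$ to $\ov{\fg}_0$. Consider the stabilizer in $\ov{G}_x$ of any set of homogeneous elements. As in Lemma \ref{log-lem}(iii), $\log$ identifies its formal neighborhood of $1$ with that of $0$ in a linear subspace. So all such stabilizers are smooth.

We next use Richardson's argument \cite{R}, over an algebraic closure. For $Y\in\ov{\fg}^i_a$, let $X$ be the variety of $Y'\in\ov{\fg}^i_a$ such that $\ad Y'$ is conjugate to $\ad Y$ under $\GL(\ov{\fg})$. A tangent vector $Z$ to $X$ at $Y'$ satisfies $\ad Z=[A,\ad Y']$ for some endomorphism $A$. Projecting $A$ to $\ov{\fg}$, then to $\ov{\fg}^i$, and then to degree $0$, we get $Z\in[\ov{\fg}^i_0,Y']$. Hence $X$ is a finite union of $\ov{G}^i$-orbits, each open and closed in $X$.

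(i) For semisimple $Y$ the variety $X$ is closed. So the $\ov{G}^{i-1}$-orbit of $\ov{\xi}_i$ is closed, and the orbit map is finite. Reductivity follows by induction from Matsushima's criterion.

(ii) For $Y=\ov{\nu}$, the variety $X$ contains all nonzero multiples of $\ov{\nu}$, so infinitely many of them lie in one orbit. Thus the stabilizer in $\ov{M}$ of the line through $\ov{\nu}$ maps onto ${\mathbb G}_m$. The kernel is smooth, so this stabilizer is smooth and has a maximal torus defined over $\ov{F}$. The character is nontrivial on this torus and is defined over $\ov{F}$. Therefore it is nontrivial on the maximal split subtorus.

(iii) By induction, a given element lifts to $g\in G^{i-1}_0(R)$. Then $g\xi_i-\xi_i\in\fg^{i-1}_{(-r_i)+}(R)$. Since $\ad\ov{\xi}_i$ is invertible on $\ov{\fn}^i$, we can remove the $\fn^i$-component of this difference by multiplying $g$ successively by elements of $\exp\fn^i_{0+}$. Now $g\xi_i$ commutes with $\xi_i$, and we claim that they are equal.

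This can be checked place by place, so let $R$ be a valuation ring. Over an algebraic closure of $R[1/\pi]$, both elements lie in one Cartan subalgebra, and $g\xi_i=w\xi_i$ for some $w$ in the Weyl group. The element $w$ fixes the reduction of the rescaled $\xi_i$. As $p$ is prime to the order of the Weyl group, $w$ is a product of reflections that fix this reduction \cite{St}. These reflections fix $\xi_i$, because $\xi_i$ is good.
\end{proof}

\subsection{The map to the Jacobi group}\label{groups-sec}

An element $g\in G^i_0(\A)$ acts on $\fg$ linearly over $E=F_K[\ad\xi_i]$. Put
$$\phi_i(g)=\theta_i({\det}_E\Ad g).$$
This character is trivial on $G^i_0(F)$, and its definition does not involve $x$. For $g\in G^i_{r_i}(\A)$, a computation in an $E$-basis splitting the filtration gives $\det_E\Ad g\equiv1+\tr_E(\Ad g-1)$ modulo $E_{2r_i}\ot\A$. Hence
\begin{equation}\label{phi-eq}
\phi_i(g)=\psi\lan\xi_i,\log g\ran\quad\text{for } g\in G^i_{r_i}(\A).
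\end{equation}

Let $\Heis(V)=V(\ov{\A})\times\C^*$, with the product $(w,z)(w',z')=(w+w',zz'\psi(\frac12B(w,w')))$, where $B$ is the symplectic form. Put $\JJ=\ov{M}(\ov{\A})\ltimes\Heis(V)$. By Lemma \ref{log-lem}, the sets
$$N^i=\exp(\fn^i_{s_i}+\fg^i_{r_i}),\qquad N^i_+=\exp(\fn^i_{s_i+}+\fg^i_{r_i})$$
are subgroups of $G^{i-1}_{0+}$, normalized by $G^i_0$. By the same lemma,
$$j_i:N^i(\A)\to\Heis(V^i),\qquad j_i(u)=(\ov{\log u},\ \psi\lan\xi_i,\log u\ran)$$
is a $G^i_0(\A)$-equivariant homomorphism.

Put $Q^i=M_0N^d\cdots N^{i+1}\sub G^i_0$. We define homomorphisms $\iota^i:Q^i(\A)\to\JJ$ by $\iota^d(m)=\ov{m}$ and
\begin{equation}\label{iota-eq}
\iota^{i-1}(gu)=\phi_i(g)\,\iota^i(g)\,j_i(u),\qquad g\in Q^i(\A),\ u\in N^i(\A).
\end{equation}
To justify this, assume that $\iota^i$ is a homomorphism which is trivial on $G^i_{r_{i+1}+}$, where $r_{d+1}=0$. We have $Q^i\cap N^i=G^i_{r_i}$. On this group $\iota^i=1$, and $\phi_i=j_i$ by \eqref{phi-eq}, so $\iota^{i-1}$ is well defined. It is a homomorphism because $g$ and $\iota^i(g)$ both act on $V^i$ through $\ov{g}$. It is trivial on $G^{i-1}_{r_i+}\sub N^i$, so the induction continues.

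We put $Q=Q^0$ and $\iota=\iota^0$. By Lemma \ref{stab-lem}(iii),
$$\C^*\cdot\iota(Q(\A))=\JJ,\qquad \iota(Q(F))=\ov{M}(\ov{F})\ltimes V(\ov{F}).$$
The pair attached to the tower is
$$J=\iota^{-1}(\C^*)=M_{0+}N^d_+\cdots N^1_+,\qquad\chi=\iota|_J.$$
It is normalized by $Q$, and $W_\bt(g)=W_x(J,\chi;g)$. For $0<a\le r_d$ we also need the subgroup $J_\bt(a)=M_aN^d_+\cdots N^1_+$. Here $r_0=\infty$.

By successive approximation, each element of $G_{0+}$ is uniquely a product
\begin{equation}\label{coord-eq}
m\exp(Y_d)\cdots\exp(Y_1),\qquad m\in M_{0+},\ Y_i\in\fn^i_{0+}.
\end{equation}
The group $J_\bt(a)$ is given by the conditions $m\in M_a$ and $Y_i\in\fn^i_{s_i+}$. Likewise, $Q$ consists of the products with $m\in M_0$ and $Y_i\in\fn^i_{s_i}$. On $J$ we have
\begin{equation}\label{chi-eq}
\chi(m\exp Y_d\cdots\exp Y_1)=\prod_i\phi_i(m\exp Y_d\cdots\exp Y_{i+1}),
\end{equation}
and {\it this formula does not involve $x$}. All subgroups of $G_{0+}$ used in the next section are cut out by $F$-lattices in the coordinates \eqref{coord-eq}, so their graded pieces are as required for a pair.

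\section{Fourier coefficients: descent to depth zero}\label{descent-sec}

In this section $D$ is any nonzero linear functional on $\SS$. We say that $D$ {\it detects} a pair $(J,\chi)$ if it is nonzero on $\SS(J,\chi)$. We say that it detects $(\bt,a)$ if it detects $J_\bt(a)$ with the character \eqref{chi-eq}. Theorem A asserts that $D$ detects $(\bt,0+)$ for some tower $\bt$.

\subsection{Lowering the depth}

\begin{prop}\label{lower-prop}
Suppose that $D$ detects $(\bt,r+)$, where $\bt$ has slopes $(r_1,\dots,r_d)$ and $0<r<r_d$. Then $D$ detects $(\bt',r)$ for a tower $\bt'$ whose slopes are either $(r_1,\dots,r_d)$ or $(r_1,\dots,r_d,r)$.
\end{prop}

\begin{proof}
{\bf Step 1. Fourier expansion}. We have $J_\bt(r)/J_\bt(r+)=\ov{\fm}_r$. By Lemma \ref{fourier-lem}(ii), there is $\eta\in\fm_{-r}$ such that $D$ detects $J_\bt(r)$ with the character $\chi_\eta=\chi\cdot\psi\lan\eta,\log m\ran$.

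Write $\eta=\xi+\nu$ as in Lemma \ref{jordan-lem}. Then $\xi$ commutes with $\eta$ and with all $\xi_i$. If $\xi\ne0$, we append $\xi_{d+1}=\xi$ to the tower, with any adapted character. We get $\fm=\fm'\oplus\fn^{d+1}$, where $\xi,\nu\in\fm'$, and the groups $M'_a$, $\ov{M}'$, $N^{d+1}$. If $\xi=0$, we keep the tower and use the same notation, with $\fm'=\fm$, $\fn^{d+1}=0$, $N^{d+1}=N^{d+1}_+=M_r$ and $\phi_{d+1}=1$. In both cases $s_{d+1}=r/2$.

The operator $\ad\ov{\eta}$ is invertible on $\ov{\fn}^{d+1}$, since it differs from $\ad\ov{\xi}$ by a commuting nilpotent operator. So $\lan\ov{\eta},[Y,Z]\ran$ is a symplectic form on $V^{d+1}=\ov{\fn}^{d+1}_{r/2}$. Using this form, put $V'=V^{d+1}\oplus V$. The map $u\mapsto(\ov{\log u},\psi\lan\eta,\log u\ran)$ is a homomorphism $N^{d+1}(\A)\to\Heis(V^{d+1})$, trivial on $M_{r_d}$. If we start the recursion \eqref{iota-eq} from it, we obtain a homomorphism
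$$\iota_\eta:N(\A)\to\Heis(V'),\qquad N=N^{d+1}N^d\cdots N^1.$$
Its restriction to $N_+=N^{d+1}_+\cdots N^1_+$ is a character extending $\chi_\eta$. We denote it again by $\chi_\eta$.

\medskip\noindent
{\bf Step 2. $D$ detects $(N_+,\chi_\eta)$}. For $r/2<b\le r$, let $J^b\sub N_+$ be the subgroup given by $Y_{d+1}\in\fn^{d+1}_b$. These subgroups increase in finitely many steps from $J^r=J_\bt(r)$ to $N_+$, with $J^b/J^{b+}=\ov{\fn}^{d+1}_b$ for $b<r$.

Let $b<r$ and $Z\in\fn^{d+1}_{r-b}$. The element $\exp Z\in M_{0+}(F)$ normalizes each $N^i_+$ with $i\le d$, and fixes the character there. For $u\in J^b\cap N^{d+1}$, conjugation by $\exp Z$ changes $\log u$ by $[Z,\log u]\in\fm_r$, modulo $\fm_{r+}$. Hence $\exp Z$ normalizes $J^b$ and multiplies $\chi_\eta$ by $\psi\lan[\eta,Z],Y_{d+1}\ran$. Since $\ad\ov{\eta}$ is invertible on $\ov{\fn}^{d+1}$, every linear form on $\ov{\fn}^{d+1}_b$ arises in this way. By Lemma \ref{fourier-lem}(ii), $\SS(J^{b+},\chi_\eta)=\SS(J^b,\chi_\eta)$.

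\medskip\noindent
{\bf Step 3. Moving the point}. By Lemma \ref{stab-lem}(ii), there is a cocharacter $\mu$ of $\ov{M}'$ over $\ov{F}$ for which $\ov{\nu}$ has positive weight. If $\ov{\nu}=0$, take $\mu=0$. The tangent cone of $\Delta$ at $x$ is a Weyl chamber of the split group $\ov{G}_x$. So, after conjugating all the data by an element of $\GG_x(F)$, we may assume that $\mu\in X_*(T)$ and that $y=x+\epsilon\mu$ lies in $\Delta$ for small $\epsilon>0$.

Only finitely many indices $a$ occur below. For each of them and for small $\epsilon$, the lattice $\fg_{y,a}$ (resp., $\fg_{y,a+}$) is the preimage in $\fg_{x,a}$ of the part of $\ov{\fg}_{x,a}$ of $\mu$-weight $\ge0$ (resp., $>0$). The $\ov{\xi}_i$ have weight $0$. Therefore, replacing $x$ by $y$ in the tower of Step 1 gives a tower $\bt'$. Moreover, $\nu\in\fg_{y,(-r)+}$.

\medskip\noindent
{\bf Step 4. $D$ detects $(\bt',r)$}. The part $V'_{>0}\sub V'$ of positive weight is isotropic, because $\ov{\eta}$ and the $\ov{\xi}_i$ have weights $\ge0$. Hence the second coordinate of $\iota_\eta$ is a character $\wt{\chi}$ of the group $\wt{J}=\iota_\eta^{-1}(V'_{>0}\times\C^*)$. The group $N(F)$ normalizes $\wt{J}$ and maps onto $V'$, and the form on $V'$ is nondegenerate. So $N(F)$ permutes transitively the twists of $\wt{\chi}$ by linear forms on $\wt{J}/N_+=V'_{>0}$. By Step 2 and Lemma \ref{fourier-lem}(ii), $D$ detects $(\wt{J},\wt{\chi})$.

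The group $J_{\bt'}(r)$ is given by $m\in M'_{y,r}$ and $Y_i\in\fn^i_{y,s_i+}$, so it lies in $\wt{J}$. For such $m$ we have $\psi\lan\nu,\log m\ran=1$. By \eqref{phi-eq}, it follows that $\psi\lan\eta,\log m\ran=\phi_{d+1}(m)$. Also $\lan\eta,Y_{d+1}\ran=0$. Thus $\wt{\chi}$ restricts to the character \eqref{chi-eq} of $\bt'$. Lemmas \ref{fourier-lem}(iii) and \ref{indep-lem} finish the proof.
\end{proof}

\subsection{Proof of Theorem A}

Since the $\delta_{0,n}(g)$ span $\SS$, the functional $D$ detects $(\bt,n)$ for some $n$, where $\bt$ is the tower with $x=0$ and $d=0$.

Suppose that $D$ detects $(\bt,a)$ for some tower with slopes $(r_1,\dots,r_d)$ and some $0<a\le r_d$. Let $r$ be the infimum of such $a$, over all towers with these slopes. The group $J_\bt(a)$ does not change when $a$ is slightly decreased. So the infimum is not attained, and $r<r_d$.

Choose detected $(\bt_j,a_j)$ with $a_j\to r$. As $\Delta$ is compact, we may assume that their points $x_j$ converge to some $x$. For large $j$,
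$$\fg_{x_j,-r_i}\sub\fg_{x,-r_i},\qquad\fg_{x,s_i+}\sub\fg_{x_j,s_i+},\qquad\fg_{x,r+}\sub\fg_{x_j,a_j}.$$
By the first inclusion, replacing $x_j$ by $x$ in $\bt_j$ gives a tower $\bt$. By the other two, $J_\bt(r+)\sub J_{\bt_j}(a_j)$, and the characters agree by \eqref{chi-eq}. Hence $D$ detects $(\bt,r+)$, by Lemmas \ref{fourier-lem}(iii) and \ref{indep-lem}.

If $r=0$, we are done. Otherwise Proposition \ref{lower-prop} gives a detected $(\bt',r)$. Since the infimum is not attained, $\bt'$ has slopes $(r_1,\dots,r_d,r)$, and we repeat the argument with this longer sequence. Slopes are determined by valuations of eigenvalues of operators on $\fg(F_K)$, so they lie in $\frac1{(\dim G)!}\Z$. They are positive and decreasing, so the process stops. \qed

\section{Hecke operators: transfer to the reduced curve}\label{transfer-sec}

In Sec.\ \ref{local-sec} we prove Proposition B. In Sec.\ \ref{C-sec} we combine it with Theorem A to prove Theorem C. Sec.\ \ref{D-sec} and \ref{E-sec} contain the proofs of Proposition D and Theorem E.

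\subsection{Local theory}\label{local-sec}

Fix a tower and an integer $n\ge1$ exceeding its slopes. Then $\iota$ is trivial on $G_{x,n}$. Put $\Gamma_v=\GG_x(\OO_v)G_{x,n}(F_v)$. We call elements of $\Gamma_v$ {\it integral}, and likewise the elements of $\fg_0(F_v)$ that are defined over $\OO_v$ modulo $\pi^n$. The maps $\log$ and $\exp$ preserve integrality. We call $v$ {\it unramified} if the following conditions hold.

\begin{enumerate}
\item[(a)] The character $\psi_v$ has conductor $\ov{\OO}_v$, and the projectors of \eqref{dec-eq} preserve integrality. The elements $\ov{\xi}_i$, the inverses of $\ad\ov{\xi}_i$ on $\ov{\fn}^i$, and the reductive groups and finite maps of Lemma \ref{stab-lem}(i) extend over $\ov{\OO}_v$.
\item[(b)] Each $\phi_i$ is trivial on the integral elements of $G^i_0(F_v)$.
\item[(c)] Each element of $\ov{G}^i(\ov{\OO}_v)$ has an integral lift in $G^i_0(F_v)$.
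\end{enumerate}

Almost all $v$ are unramified. Indeed, (a) and (b) involve only finitely many elements of $F/\pi^n$ and the continuous characters $\psi$ and $\theta_i$. If (c) failed at infinitely many places, we would get an element of $\ov{G}^i(\ov{\A})$ with no lift to $G^i_0(\A)$, contrary to Lemma \ref{stab-lem}(iii).

For unramified $v$, an element of $Q(F_v)$ is integral exactly when its coordinates $m$, $Y_i$ are integral. Therefore
\begin{equation}\label{unr-eq}
\iota(Q(F_v)\cap\Gamma_v)=\ov{M}(\ov{\OO}_v)\ltimes V(\ov{\OO}_v).
\end{equation}

\begin{lemma}\label{support-lem}
Let $v$ be unramified and $g\in\GG_x(F_v)$. If $\chi$ is trivial on $J(F_v)\cap g\Gamma_vg^{-1}$, then $g\in Q(F_v)\Gamma_v$.
\end{lemma}

\begin{proof}
The hypothesis depends only on the double coset $Q(F_v)g\Gamma_v$. So it suffices to show that if $g\in G^{i-1}_0$, then $g\in N^iG^i_0\Gamma_v$. By (b), the characters $\phi_j$ with $j<i$ are trivial on $g\exp(Y)g^{-1}$ for integral $Y\in\fg^{i-1}_{0+}$. Thus the hypothesis gives
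\begin{equation}\label{test-eq}
\psi\lan\xi_i,\Ad(g)Y\ran=1\quad\text{for integral }Y\in\fg^{i-1}_{0+}\text{ with }g\exp(Y)g^{-1}\in N^i_+.
\end{equation}

Taking $Y\in\fg^{i-1}_{r_i}$, we see that $\ov{g}^{-1}\ov{\xi}_i$ is defined over $\ov{\OO}_v$. Since the orbit map is finite, $\ov{g}^{-1}$ defines an $\ov{\OO}_v$-point of $\ov{G}^{i-1}/\ov{G}^i$. It lifts to $\ov{G}^{i-1}(\ov{\OO}_v)$ by Lang's theorem and Hensel's lemma. By (c) and Lemma \ref{stab-lem}(iii), we may therefore assume that $g=mh$, with $m\in G^i_0$ and $h\in G^{i-1}_a$ for some $a>0$.

Suppose that $a<s_i$. Then \eqref{test-eq} applies to all integral $Y\in\fn^i_{r_i-a}$, and gives $\psi\lan[\xi_i,\log h],Y\ran=1$. By (a), the $\ov{\fn}^i$-component of $\ov{\log h}\in\ov{\fg}^{i-1}_a$ is defined over $\ov{\OO}_v$. We absorb this component into $\Gamma_v$, and the $\ov{\fg}^i$-component into $m$. This increases $a$. After finitely many steps $h\in G^{i-1}_{s_i}=G^i_{s_i}N^i$, so $g\in G^i_0N^i=N^iG^i_0$.
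\end{proof}

\begin{proof}[Proof of Proposition B]
Let $\omega_\psi=\bigotimes_v\omega_v$ be the Weil representation of $\wt{M}\ltimes\Heis(V)$ (see \cite{We}). For unramified $v$, the vectors of $\omega_v$ fixed by $V(\ov{\OO}_v)$ form a line. Let $\varphi_v$ be a unit vector on this line. We split the cover over $\ov{M}(\ov{\OO}_v)$ so that this group fixes $\varphi_v$.

Let $\tau$ be a smooth genuine representation of $\wt{M}_v$. Then $Q(F_v)$ acts on $\omega_v\ot\tau$ through $\iota$. Let $\Pi(\tau)$ be the space of functions $f:\GG_x(F_v)/\Gamma_v\to\omega_v\ot\tau$ such that $f(ug)=\iota(u)f(g)$ for $u\in Q(F_v)$. The algebra $\HH_{x,v}$ acts on it by $(hf)(g)=\int f(gy)\,dh(y)$.

By Lemma \ref{support-lem}, such functions are supported on $Q(F_v)\Gamma_v$. By \eqref{unr-eq}, evaluation at $1$ is an isomorphism
$$\Pi(\tau)\simeq\varphi_v\ot\tau^{\ov{M}(\ov{\OO}_v)},$$
functorial in $\tau$. The endomorphisms of the functor of spherical vectors form the algebra $\HH(\wt{M}_v)$. So we obtain a homomorphism $\Sat_{\bt,v}$. For a spherical vector $w$ it is given by the finite sum
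\begin{equation}\label{sat-eq}
\varphi_v\ot\Sat_{\bt,v}(h)w=\int_{y\in Q(F_v)\Gamma_v/\Gamma_v}\iota(y)(\varphi_v\ot w)\,dh(y),
\end{equation}
where each $y$ is represented by an element of $Q(F_v)$.
\end{proof}

\subsection{Proof of Theorem C}\label{C-sec}

Let $\AA(\wt{M})$ be the space of genuine functions on $\ov{M}(\ov{F})\backslash\wt{M}$ that are right invariant under some open compact subgroup. Let $\AA(\JJ)$ be the similar space of functions on $(\ov{M}\ltimes V)(\ov{F})\backslash\JJ$ on which $\C^*$ acts by scalars. Let $\Theta$ be the theta functional on $\omega_\psi$. We use the standard isomorphism (cf.\ \cite{I})
\begin{equation}\label{theta-eq}
\omega_\psi\ot\AA(\wt{M})\simeq\AA(\JJ),\qquad(\varphi\ot f)(mu)=\Theta(\omega_\psi(\wt{m}u)\varphi)\,f(\wt{m}).
\end{equation}
Here is its proof. The functional $\Theta$ identifies $\omega_\psi$ with the smooth functions on $V(\ov{F})\backslash\Heis(V)$ on which $\C^*$ acts by scalars. So for $\Phi\in\AA(\JJ)$ there is a unique $f(\wt{m})\in\omega_\psi$ with $\Phi(mu)=\Theta(\omega_\psi(\wt{m}u)f(\wt{m}))$ for all $u\in\Heis(V)$. The function $f$ is genuine, smooth and left $\ov{M}(\ov{F})$-invariant. Its values are fixed by one open compact subgroup of $V(\ov{\A})$, so they span a finite-dimensional space.

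\medskip\noindent
{\bf Step 1. An eigenfunction on $\wt{M}$}. By Theorem A, $D(W_\bt(g))\ne0$ for some tower $\bt$ and some $g$. For any $g\in\GG_x(\A)$ define
$$\Phi_g(z\,\iota(u))=z\,D(W_\bt(ug)),\qquad z\in\C^*,\ u\in Q(\A).$$
Under left translations, $W_\bt$ is $Q(F)$-invariant and transforms by $\chi$ under $J(\A)$. It is right invariant under $\GG_x(\OO)G_{x,n}(\A)$. Hence $\Phi_g$ is a well defined element of $\AA(\JJ)$, and $\Phi_{ug}=\iota(u)\Phi_g$ for $u\in Q(\A)$. By Lemma \ref{support-lem}, we can choose $g$ with $\Phi_g\ne0$ and $g_v=1$ for all unramified $v$.

For such $v$, the function $y\mapsto\Phi_{gy}$ on $\GG_x(F_v)$ belongs to $\Pi(\tau)$, where $\tau=(\bigotimes_{v'\ne v}\omega_{v'})\ot\AA(\wt{M})$. If $c$ specializes to $v$, then $h_{c,\la}$ multiplies this function by $\beta(c,\la)$, by Lemma \ref{hecke-lem}. Now expand $\Phi_g$ by \eqref{theta-eq} in a basis of $\bigotimes_{v\text{ ramified}}\omega_v$, and let $f$ be a nonzero coefficient. Then $f\in\AA(\wt{M})$ is spherical at all unramified $v$, and
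\begin{equation}\label{eigen-eq}
\Sat_{\bt,v}(h_{c,\la})f=\beta(c,\la)f.
\end{equation}

\medskip\noindent
{\bf Step 2. A cuspidal representation}. The operators in \eqref{eigen-eq} need not generate $\HH(\wt{M}_v)$, so one more argument is needed. Choose a parabolic subgroup of $\ov{M}$, with Levi subgroup $L$, which is minimal among those along which $f$ has a nonzero constant term. Restricting a suitable translate of the normalized constant term, we get a nonzero cuspidal function on $\wt{L}$. Outside a finite set $\Sigma$ it is spherical and satisfies \eqref{eigen-eq}, with the operators replaced by their constant terms.

Let $\Xi$ be a central lattice of $\wt{L}$ which is cocompact modulo rational points in the center. By Harder's theorem (see \cite[I.2.7--I.2.9]{MW} for covers), cuspidal functions of a given level are supported on a fixed finite union of $\Xi$-orbits of double cosets. Cuspidality and \eqref{eigen-eq} form a $\Xi$-invariant system of linear conditions, each involving finitely many values. So the space of solutions of our level is the dual of a nonzero finitely generated $\C[\Xi]$-module.

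This space therefore has a nonzero eigenspace for $\Xi$, which is finite-dimensional. The eigenspace is stable under the spherical Hecke algebras of $\wt{L}$ outside $\Sigma$, which are commutative \cite[Sec.\ 3.2]{Li}. A common eigenvector generates a sum of irreducible genuine cuspidal representations. Let $\tau$ be one of them. Then $\beta(c,\la)$ is the value of $\Sat_{\bt,v}(h_{c,\la})$ at the Satake parameter of $\tau_v$, for all $v\notin\Sigma$.

\medskip\noindent
{\bf Step 3. The Galois parameter}. We use the following theorem of V.~Lafforgue \cite{Laf}, extended to covers by Zhao \cite{Z}. Let $\wt{L}$ be a Brylinski--Deligne cover of a connected reductive group over $\ov{F}$, and let $\tau$ be an irreducible genuine cuspidal representation on which $\Xi$ acts trivially. Then there is a Langlands parameter with values in ${}^L\wt{L}(\ov{\mathbb Q}_l)$ whose Frobenius class at almost every $v$ gives the Satake parameter of $\tau_v$.

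Our cover is of this type, since it is pulled back from the metaplectic group. Our $\tau$ becomes trivial on $\Xi$ after a twist by a character that factors through the degree map of $L(\ov{\A})$. Applying the theorem and twisting back, we get a parameter $\sigma$ of the Weil group. After enlarging $\Sigma$, it satisfies the assertion of Theorem C. \qed

\subsection{Proof of Proposition D}\label{D-sec}

We work modulo $\pi^n$. Translating $f$, we may choose $\varphi\in\omega_\psi$ so that $\Phi=\varphi\ot f\in\AA(\JJ)$ has $\Phi(1)\ne0$. Choose a large finite set $\Sigma$ and an open compact subgroup $U=U_\Sigma\times\prod_{v\notin\Sigma}\Gamma_v$ such that $\iota(Q(\A)\cap U)$ fixes $\Phi$. Let $\Psi$ be the right $U$-invariant function supported on $Q(\A)U$ and equal to $\Phi\circ\iota$ on $Q(\A)$. By the proof of Proposition B, it has the required eigenvalues outside $\Sigma$. As in the orbit decomposition of \cite[Sec.\ 3.2]{BKP}, consider
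$$g\mapsto\sum_{\gamma\in Q(F)\backslash\GG_x(F)}\Psi(\gamma g).$$
The variety $\ov{M}\backslash\ov{G}_x$ is affine, and the successive quotients of the groups $QG_a$, $a>0$, are vector spaces. Hence a compact subset of $Q(\A)\backslash\GG_x(\A)$ contains finitely many rational points, and the sum is locally finite. After shrinking $U_\Sigma$, only the trivial coset contributes at $g=1$. So the sum is a nonzero function with the same eigenvalues. \qed

\subsection{Proof of Theorem E}\label{E-sec}

Since $x=0$, the $r_i$ are integers. Apply the proof of Lemma \ref{jordan-lem} successively in the centralizers. It shows that over $O_\Omega$ the elements $\pi^{r_i}\xi_i$ can be conjugated simultaneously into $\ft$, with every root value zero or a unit. So their centralizer $M\sub G_F$ is a form of a Levi subgroup. We work modulo $\pi^n$ and discard finitely many more $v$, so that $M$ is reductive over $\OO_v$. The character $\phi_v$ is the restriction of $\prod_i\phi_i$ to $M(F_v)$.

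We first fix the normalizations. The points of $\Gr_{c,\la}$ with a given reduction in the cell $\Gr_\la$ form one orbit of $A=G_{0,1}(\OO_v)$. We scale $h_{c,\la}$ so that each such orbit has mass $q_v^{-2\lan\rho,\la\ran}$.

For $\mu\in X_v^+$, put $t=\mu(f_c)$, and let $\wt{t}\in\wt{M}_v$ lift its reduction. Write $d_i=d_i(\mu)$, and let $d_M$ be the analogous sum over the roots of $M$. The space $V^i$ is $\ov{\fn}^i$ if $s_i\in\Z$, and is zero otherwise. The Schr\"odinger model gives
\begin{equation}\label{weil-eq}
(\omega_v(\wt{t})\varphi_v,\varphi_v)=\gamma\prod_{i:\ s_i\in\Z}q_v^{-d_i/2},\qquad|\gamma|=1.
\end{equation}
Let $e$ be the idempotent of $\ov{M}(\ov{\OO}_v)$, and let $n_\mu$ be the number of cosets in the double coset of $\ov{t}$. We define $T_\mu=q_v^{-d_M/2}n_\mu\gamma\cdot e\,\wt{t}\,e$. This does not depend on the lift $\wt{t}$.

Now sort the terms of \eqref{sat-eq} by the double coset $\mu\in X_v^+$ of the reduction of $y$. This reduction lies in the closure of $\Gr_\la$, so $\mu$ is conjugate to a dominant coweight $\la'\le\la$. It remains to compute the contribution of $\mu$ when $\la'=\la$. By $M(\OO_v)$-invariance, it is $n_\mu$ times the projection to spherical vectors of the contribution of the orbit $At$.

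Put $A'=tAt^{-1}$ and $B=Q(F_v)\cap G_{0,1}(F_v)$. For $u\in A$, we have $ut\in Q(F_v)\Gamma_v$ if and only if $u\in BA'$. We claim that
$$A\cap BA'=(A\cap B)(A\cap A').$$
In degree $j\ge1$, the graded pieces of $A$ and $A'$ are $\Lambda=\fg(\ov{\OO}_v)$ and $\Ad(\ov{t})\Lambda$. Both are compatible with \eqref{dec-eq}. The graded piece of $B$ is $\ov{B}_j=(\ov{\fm}\oplus\bigoplus_{s_i\le j}\ov{\fn}^i)\ot\ov{F}_v$. An element lying in several of these pieces lifts, by $\exp$, to the intersection of the corresponding groups.

Suppose that $u=ba'$, with $b\in B$ and $a'\in A'$ of depth $\ge j$. Moving an element of $B\cap A'$ from $a'$ to $b$, we may assume that $\ov{a}'$ is orthogonal to $\ov{B}_j$. Then $\ov{b}$ and $\ov{a}'$ are the components of $\ov{u}$, so they lie in $\Lambda$. Multiplying $u$ by elements of $A\cap B$ on the left and of $A\cap A'$ on the right, we pass to depth $j+1$. This proves the claim.

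Thus the contributing points form the orbit $(A\cap B)t$. Counting in each degree, we find that its proportion in $At$ is
$$\prod_{j\ge1}\ \prod_{i:\ s_i>j}q_v^{-d_i}=\prod_iq_v^{-(\lceil s_i\rceil-1)d_i}.$$
By \eqref{unr-eq}, $\iota(A\cap B)\sub V(\ov{\OO}_v)$. So on this orbit the $\varphi_v$-component of the integrand in \eqref{sat-eq} is constant, equal to $\phi_v(t)\,(\omega_v(\wt{t})\varphi_v,\varphi_v)\,\wt{t}w$. The product of the proportion and \eqref{weil-eq} is $\gamma\prod_iq_v^{-(s_i-1/2)d_i}$, whatever the parities of the $r_i$. Hence the contribution of $\mu$ is
$$q_v^{-2\lan\rho,\la\ran}\,q_v^{(d_M+\sum_id_i)/2}\,q_v^{-\kappa(\mu)}\,\phi_v(t)\,T_\mu.$$
Since $d_M+\sum_id_i=2\lan\rho,\la\ran$, this is the stated term. \qed

\begin{thebibliography}{99}

\bibitem{AR} J.~Adler, A.~Roche, {\it An intertwining result for $p$-adic groups}, Canad. J. Math. 52 (2000), 449--467.

\bibitem{BK1} A.~Braverman, D.~Kazhdan, {\it Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. 184 (2006), 57--84.

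\bibitem{BK2} A.~Braverman, D.~Kazhdan, {\it Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, Proc. ICM 2022, Vol.~2, 796--824; arXiv:2112.08139.

\bibitem{BK3} A.~Braverman, D.~Kazhdan, {\it Square-integrable representations and Hecke eigenvalues over a local non-archimedean field}, arXiv:2610.17317.

\bibitem{BKP} A.~Braverman, D.~Kazhdan, A.~Polishchuk, {\it Automorphic functions for nilpotent extensions of curves over finite fields}, arXiv:2303.16259.

\bibitem{BKPW} A.~Braverman, D.~Kazhdan, A.~Polishchuk, K.~F.~Wong, {\it Hecke operators for curves over non-archimedean local fields and related finite rings}, arXiv:2305.09595.

\bibitem{CS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, {\it Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979), 105--134.

\bibitem{EFK1} P.~Etingof, E.~Frenkel, D.~Kazhdan, {\it Hecke operators and analytic Langlands correspondence for curves over local fields}, arXiv:2103.01509.

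\bibitem{EFK2} P.~Etingof, E.~Frenkel, D.~Kazhdan, {\it Analytic Langlands correspondence for $\PGL_2$ on ${\mathbb P}^1$ with parabolic structures over local fields}, arXiv:2106.05243.

\bibitem{F} J.~Fintzen, {\it Types for tame $p$-adic groups}, Ann. of Math. 193 (2021), 303--346.

\bibitem{GK} D.~Gaitsgory, D.~Kazhdan, {\it Algebraic groups over a $2$-dimensional local field: some further constructions}, in Studies in Lie Theory, Progr. Math. 243, Birkh\"auser, 2006, 97--130.

\bibitem{I} T.~Ikeda, {\it On the theory of Jacobi forms and Fourier--Jacobi coefficients of Eisenstein series}, J. Math. Kyoto Univ. 34 (1994), 615--636.

\bibitem{KV} D.~Kazhdan, Y.~Varshavsky, {\it Endoscopic decomposition of certain depth zero representations}, in Studies in Lie Theory, Progr. Math. 243, Birkh\"auser, 2006, 223--301.

\bibitem{KY} D.~Kazhdan, A.~Yom Din, {\it On irreps of a Hecke algebra of a non-reductive group}, arXiv:2209.05536.

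\bibitem{Kim} J.-L.~Kim, {\it Supercuspidal representations: an exhaustion theorem}, J. Amer. Math. Soc. 20 (2007), 273--320.

\bibitem{Ko} M.~Kontsevich, {\it Notes on motives in finite characteristic}, in Algebra, Arithmetic, and Geometry, Vol.~II, Progr. Math. 270, Birkh\"auser, 2009, 213--247.

\bibitem{Laf} V.~Lafforgue, {\it Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018), 719--891.

\bibitem{Li} W.-W.~Li, {\it La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. I}, arXiv:1004.4011.

\bibitem{MW} C.~M{\oe}glin, J.-L.~Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{MP} A.~Moy, G.~Prasad, {\it Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994), 393--408.

\bibitem{R} R.~W.~Richardson, {\it Conjugacy classes in Lie algebras and algebraic groups}, Ann. of Math. 86 (1967), 1--15.

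\bibitem{St} R.~Steinberg, {\it Torsion in reductive groups}, Adv. Math. 15 (1975), 63--92.

\bibitem{We} A.~Weil, {\it Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964), 143--211.

\bibitem{Wo} K.~F.~Wong, {\it Automorphic functions for square-zero extensions of curves over finite fields}, arXiv:2608.02514.

\bibitem{Ya} D.~Yang, {\it Categorical Moy--Prasad theory}, arXiv:2104.12917.

\bibitem{Yu} J.-K.~Yu, {\it Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001), 579--622.

\bibitem{Z} Y.~Zhao, {\it Spectral decomposition of genuine cusp forms over global function fields}, Compos. Math. 160 (2024), 1194--1260; corrected version, arXiv:2302.13023.

\end{thebibliography}

\end{document}
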